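# Supercuspidal representations are compactly induced in good residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-archimedean local field of residue characteristic $p\ge 7$. We prove that every irreducible supercuspidal complex representation of every connected reductive group over $F$ is compactly induced from an open subgroup that is compact modulo the centre. The same holds for every odd good $p$, provided that for $p=3$ there is no wildly ramified triality factor.

## 1. Introduction

The *compact induction conjecture* asserts that every irreducible supercuspidal representation of a reductive $p$-adic group is compactly induced from an open subgroup that is compact modulo the centre. See [JW] for a recent account. It is known in the following cases:

- representations of depth zero (Moy–Prasad [MP], Morris [Mo]);
- $\mathrm{GL}_n$ and $\mathrm{SL}_n$ (Bushnell–Kutzko [BK1, BK2]), and $\mathrm{GL}_m(D)$ (Sécherre–Stevens [SeSt]);
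- unitary, symplectic and special orthogonal groups and their quaternionic forms, for $p\neq2$ (Stevens [St], Skodlerack [Sk]);
- groups of relative rank one (Weissman [We]);
- tamely ramified groups when $p$ does not divide the order of the absolute Weyl group (Fintzen [Fi], improving on Kim [Ki]). Here Yu's construction [Yu] is exhaustive.

Further supercuspidal representations are constructed in [Ng] and [FS], among other places. We prove the following.

**Theorem A.** *Let $H$ be a connected reductive group over $F$. Write the simply connected cover of its derived group as $\prod_i\mathrm{Res}_{F_i/F}G_i$, with each $G_i$ absolutely almost simple. Assume that $p$ is odd and good for $H$, and that each $G_i$ splits over a tamely ramified extension of $F_i$. Then every irreducible supercuspidal complex representation of $H(F)$ is compactly induced from the stabiliser of a point of the reduced building.*

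The field $F$ may have any characteristic, and $H$ itself need not be tame. The theorem covers:

- **for $p\geq7$, every connected reductive group;**
- for $p=5$, every group without a factor of type $E_8$;
- for $p=3$, every group whose factors have type $A,B,C,D$ and are not wildly ramified triality forms.

New cases include $E_6$ for $p=5$, $E_7$ for $p=5,7$, and $E_8$ for $p=7$. They also include spin groups, and arbitrary isogeny and similitude forms of classical groups, for odd $p$ dividing the order of the Weyl group. We prove nothing for bad primes or for $p=2$.

Yu's construction is not exhaustive in this range. Its representations have depth in $\mathbb Z_{(p)}$, whereas the simple supercuspidal representations of split $\mathrm{Spin}_{2p+1}$ have depth $1/2p$.

### Method

Mayeux [Ma] compared the constructions of Bushnell–Kutzko and Yu. His key observation is that an element of a tame extension is *minimal* in the sense of Bushnell–Kutzko exactly when it is *generic* in the sense of Yu, and that this depends only on its leading term.

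A wild minimal element $\beta$ is not generic. However, for $q$ a large power of $p$, the leading term of $\beta^q$ is tame, so Mayeux's dictionary makes it generic. This statement has an analogue in other groups, obtained from the $p$-operation of the graded Lie algebra. We attach to a minimal $K$-type $X$ a Yu-generic element $Z\approx X^{[q]}$, whose centraliser $L$ is a proper tame twisted Levi subgroup (§5).

The element $X$ lies in $\mathrm{Lie}(L)$ but need not be central, so Yu's construction does not apply to it. Nevertheless $(\operatorname{ad}X)^{(q-1)/2}$ identifies the symplectic forms defined by $X$ and by $Z$. We can therefore use one Weil representation, attached to $Z$, to descend to $L$ (§7). Induction reduces the theorem to type $A$, where Bushnell–Kutzko theory handles wild ramification (§4).

For $\mathrm{GL}_n$, the passage to a tame subfield appears in Bushnell and Henniart's tame parameter fields [BH]. Our intertwining argument adapts those of Adler [Ad] and Yu. The arguments along geodesics follow ideas from [ScSt, MeSo, BeSa]. Dat and Fintzen [DF] use coherent systems of Heisenberg–Weil representations on the building to reduce tame blocks to depth zero, and §7 is in the same spirit.

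## 2. Conventions and standard facts

Let $\mathfrak o\supset\mathfrak p$ be the integers of $F$ and their maximal ideal. Extend the valuation of $F$ to its algebraic closure. Fix a character $\psi$ of $F$ that is trivial on $\mathfrak p$ but not on $\mathfrak o$. Throughout, $p$ is odd. We use the same letter for a group and its rational points.

Let $G$ be a tame group, that is, one split by a tame extension. We write $\mathcal B(G)$ for its reduced building and $G_{y,s}$, $\mathfrak g_{y,s}$ for its Moy–Prasad filtrations. The depth of an irreducible representation $V$ is the least $r\geq 0$ such that $V^{G_{y,r+}}\ne0$ for some $y$. It is rational [MP].

**Tame descent** ([Yu, §2], [KP]). Let $E/F$ be tame and Galois with group $\Gamma$. The building, the Lie algebra filtrations and the positive-depth group filtrations over $F$ are the $\Gamma$-fixed points of those over $E$. The filtration of $\mathfrak g(E)$ at a rational point is the scalar extension of that of $\mathfrak g$. Moreover $H^1(\Gamma,-)$ vanishes on vector spaces over the residue field $k_E$ with semilinear action. Hence it vanishes on lattices and pro-$p$ groups filtered by such spaces.

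**(B1)** We say that $z$ is *near* $y$ if it lies in a sufficiently small neighbourhood of $y$. This relation is not symmetric. For the finitely many levels $s$ under consideration, we then have
$$G_{y,s+}\subset G_{z,s+}\subset G_{z,s}\subset G_{y,s},$$
and likewise for the filtrations of $\mathfrak g$ and $\operatorname{End}(\mathfrak g)$.

**(B2)** Let $K_y$ denote $G_{y,s+}$, with $s\ge 0$. If $w$ lies on the segment $[y,z]$, then
$$K_w=(K_w\cap K_y)(K_w\cap K_z).$$
The same holds for Yu's groups $(L,G)_{y,(s+,s/2+)}$ on the building of a tame twisted Levi subgroup $L$, and for the corresponding lattices.

Indeed, the direction of the segment defines opposite parabolic $F$-subgroups $MU^\pm$, and these groups have Iwahori decompositions. Along the segment the $M$-component is constant, one unipotent component increases, and the other decreases. The same decomposition shows that $G_{z,s+}=(G_{\rm der})_{z,s+}\,G_{y,s+}$ for $z$ near $y$.

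**(B3)** Let $G$ be semisimple. An irreducible supercuspidal representation $V$ is admissible, unitary, and projective among smooth representations. For $v\in V$ and $s\ge 0$, the projection of $v$ to $V^{G_{y,s+}}$ vanishes for $y$ outside a bounded set. This follows because matrix coefficients have compact support and $G$ acts cocompactly on $\mathcal B(G)$.

## 3. An equivariant statement

Let $G=\prod_iG_i(F_i)$, with each $G_i$ tame, absolutely almost simple and simply connected over a finite separable extension $F_i$ of $F$. The empty product is allowed. Define $\mathcal B(G)$, the filtrations, and $G_{\rm ad}=\prod_iG_{i,\rm ad}(F_i)$ factor by factor.

**Definition.** The group $G$ has *property (P)* if every irreducible supercuspidal $(\sigma,V)$, of depth $r$ say, has a decomposition $V=\bigoplus_{y\in\mathcal B(G)}V[y]$ such that:

- **(P1)** $V[y]\subset V^{G_{y,r+}}$;
- **(P2)** $A\,V[y]=V[ay]$ whenever $a\in G_{\rm ad}$ and $A\in \mathrm{GL}(V)$ satisfy $A\sigma(g)=\sigma(a(g))A$ for all $g\in G$.

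Property (P) passes to products, since $\sigma$ and $A$ are then tensor products. We shall prove:

**Theorem B.** *If $G$ is tame, absolutely almost simple and simply connected, and $p$ is odd and good for $G$, then $G$ has (P).*

**Lemma 3.1.** *Suppose $G$ has (P). Let $G\xrightarrow{\iota}H\to G_{\rm ad}$ be homomorphisms of abstract groups whose composite is the natural map. Assume $h\iota(g)h^{-1}=\iota(\bar h(g))$, where $\bar h$ is the image of $h$. Let $W$ be a representation of $H$ that is smooth on $G$ and contains an irreducible supercuspidal $G$-representation $(\sigma,V)$ of depth at most $r$. Let $W^0$ be the $H$-span of the $\sigma$-isotypic part. Then*
$$W^0=\bigoplus_yW^0[y],\qquad hW^0[y]=W^0[\bar hy],\qquad W^0[y]\subset W^{G_{y,r+}}.$$
*The summands are orthogonal for every $G$-invariant sesquilinear form on $W^0$.*

*Proof.* Write the isotypic part as $V\otimes M$. By Schur's lemma, an element $h$ preserving it acts as $A\otimes B$, with $(\bar h,A)$ as in (P2). So $h$ sends $V[y]\otimes M$ to $V[\bar hy]\otimes M$. The space $W^0$ is the direct sum of the distinct translates of $V\otimes M$, and we transport the decomposition to each translate.

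By irreducibility, the points $y$ with $V[y]\neq0$ form one $G$-orbit. An inner product on one $V[y]$ that is invariant under the stabiliser of $y$ therefore extends to an invariant inner product on $V$ making the summands orthogonal. By Schur's lemma, an invariant sesquilinear pairing between two irreducible unitary representations is zero if they are not isomorphic, and is otherwise a multiple of the inner product. This gives the last assertion. ∎

*Theorem B implies Theorem A.* Let $\tau$ be an irreducible supercuspidal representation of $H$, and let $G=\prod G_i(F_i)$. The proper Jacquet modules of $\tau|_G$ vanish. So an irreducible subquotient of $\tau|_G$ is supercuspidal, and by projectivity it is a subrepresentation. Lemma 3.1 gives an $H$-equivariant decomposition $\tau=\bigoplus_y\tau[y]$. By irreducibility it is supported on one orbit. Thus $\tau=\text{c-Ind}_{\mathrm{Stab}_H(y)}^H\tau[y]$. ∎

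**Depth zero.** If $V$ is supercuspidal of depth zero, put $V[y]=V^{G_{y,0+}}$. This vanishes unless $y$ is a vertex [MP, second paper, §6]. Given $y\ne z$, choose a non-vertex $w\in[y,z]$. By (B2), the pairing between $V[y]$ and $V[z]$ factors through the projection to $V[w]=0$. So the spaces $V[y]$ are mutually orthogonal. They span $V$, and (P1) and (P2) are clear.

## 4. Type A

Let $G$ be as in Theorem B and of type $A$. Then $G$ is the derived group of $\tilde G=\mathrm{GL}_m(D)$, or of the unitary group $\tilde G$ of a hermitian form for a quadratic extension $K/F$. The group $G_{\rm ad}$ acts on $\tilde G$, through inner automorphisms or similitudes. It acts trivially on the centre and on $\tilde G/G$.

Let $\mathfrak T$ be the set of extended maximal simple types of $\tilde G$ in the first case, and of cuspidal types in the second. Depth zero is included. We use three known facts.

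- **(T1)** Compact induction is a bijection from the conjugacy classes in $\mathfrak T$ to the classes of irreducible supercuspidal representations of $\tilde G$. See [BK1, SeSt] for $\mathrm{GL}_m(D)$, and [St], [MiSt, Appendix A] and the main theorem of [KSS] for unitary groups. A summary is in [HV].
- **(T2)** If $(J,\lambda)\in\mathfrak T$ induces a representation of depth $d$, then $\tilde G_{y,d+}\subset\ker\lambda$ for some $y$. Indeed, the underlying stratum $[\Lambda,n,0,\beta]$ is null or fundamental, $\lambda$ is trivial on $U^{n+1}(\Lambda)$, and lattice filtrations are Moy–Prasad filtrations [BL, Le].
- **(T3)** The set $\mathfrak T$ is stable under $G_{\rm ad}$, by transport of structure.

**Lemma 4.1.** *Let $(J,\lambda)\in\mathfrak T$. Then $(J,\lambda\otimes\phi)\in\mathfrak T$ for every character $\phi$ of $\tilde G/G$ of sufficiently large depth.*

*Proof.* This is the argument of the appendix to [BK2, II], and we use the standard notation for strata. Let $[\Lambda,n,0,\beta]$ be the simple, or skew semisimple, stratum underlying $\lambda$. In the unitary case, extend $\phi$ from the norm-one principal units to a character of $1+\mathfrak p_K$ invariant under $t\mapsto\bar t^{-1}$. Through the determinant, $\phi$ is then defined on the subgroup $U^1(\Lambda)$ of the ambient general linear group.

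There is a central element $c$, skew in the unitary case, such that $\phi=\psi_c$ on $U^{[n'/2]+1}(\Lambda)$, where $n'=-\nu_\Lambda(c)$. Take $\phi$ deep enough that $n'>2n$.

Adding $c$ to an element changes neither the algebra it generates nor its adjoint action. So if $\beta=\gamma_0,\dots,\gamma_s,0$ is a defining sequence, then $\gamma_0+c,\dots,\gamma_s+c,c$ is one for $\beta+c$. (Omit the last terms if $\gamma_s$ is central.) Thus $[\Lambda,n',0,\beta+c]$ is a stratum of the same kind, with the same centraliser and the same groups $H^j$ and $J^j$.

Multiplication by $\phi$ carries the simple or semisimple characters for $\gamma_i$ to those for $\gamma_i+c$, by descending induction on $i$. If $\gamma_i$ is central or zero, the product factors through the determinant and equals $\psi_{\gamma_i+c}$ on $U^{[n'/2]+1}(\Lambda)$, as required.

In the inductive step, a simple character must factor through the determinant on the centraliser, be invariant under the normaliser, and have the form $\theta_{i+1}\psi_{\gamma_i-\gamma_{i+1}}$ on a prescribed subgroup. These conditions are preserved, because $\phi$ factors through the determinant and $\gamma_i-\gamma_{i+1}$ is unchanged. The block conditions for semisimple characters then follow from the simple case.

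Heisenberg representations, transfers and $\beta$-extensions are characterised by restriction, induction and intertwining. These operations commute with twisting by $\phi$. So the twist of a $\beta$-extension is a $(\beta+c)$-extension, and we keep the same depth-zero factor. ∎

**Proposition 4.2.** *The group $G$ has (P).*

*Proof.* Let $(\sigma,V)$ be irreducible supercuspidal of depth $r$. There is an irreducible supercuspidal $(\pi,\tilde V)$ of $\tilde G$ whose restriction to $G$ is a finite direct sum of irreducibles containing $V$ [He].

Choose $x$ with $V^{G_{x,r+}}\neq0$. The abelian group $\tilde G_{x,r+}/G_{x,r+}$ embeds in $\tilde G/G$ and has an eigenvector in $\tilde V^{G_{x,r+}}$. After twisting by a character of $\tilde G/G$, we may therefore assume that $\pi$ has depth at most $r$.

Write $\tilde V=\bigoplus_{g\in\tilde G/J}\pi(g)U_0$, where $U_0$ realises $(J,\lambda)\in\mathfrak T$. For a summand $U$, put
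$$C(U)=\{y\in\mathcal B(G):U\subset\tilde V^{G_{y,r+}}\}.$$
This set is nonempty by (T2), closed by (B1), convex by (B2) and bounded by (B3). It therefore has a circumcentre $c(U)\in C(U)$. Let $\tilde V[y]$ be the sum of the summands $U$ with $c(U)=y$.

For $a\in G_{\rm ad}$, let $\mathcal E_a$ be the finite-dimensional space of $A\in\operatorname{End}(\tilde V)$ with $A\pi(g)=\pi(a(g))A$ for all $g\in G$. We claim that
$$A\tilde V[y]\subset\tilde V[ay]\qquad(A\in\mathcal E_a).$$

The group $\tilde G$ acts smoothly on $\mathcal E_a$ by $A\mapsto\pi(a(g))A\pi(g)^{-1}$. Both $G$ and the centre act trivially, so the action factors through a compact abelian group. We may thus assume that $A$ is an eigenvector, with character $\chi$.

Then $A$ is invertible, and $AU_0$ realises the pair $a(J,\lambda\otimes\chi)$, which induces $\pi$. Take $\phi$ sufficiently deep. By Lemma 4.1 and (T3), both $(J,\lambda\otimes\phi)$ and $a(J,\lambda\otimes\chi\phi)$ lie in $\mathfrak T$. Both induce $\pi\otimes\phi$, so they are conjugate by (T1). Hence $a(J,\lambda\otimes\chi)$ is conjugate to $(J,\lambda)$.

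Since $\lambda$ has multiplicity one in $\pi$, the space $AU_0$ is one of the summands. So $A$ permutes the summands. Clearly $C(AU)=aC(U)$, and the claim follows.

A $G$-equivariant projection $\tilde V\to V$ lies in $\mathcal E_1$. Hence $V=\bigoplus_y(V\cap\tilde V[y])$. Any $A$ as in (P2), composed with this projection, lies in $\mathcal E_a$. This proves (P). ∎

## 5. A generic element attached to a minimal K-type

In §§5–8, $G$ is as in Theorem B and **not of type $A$**, and $(\pi,V)$ is irreducible supercuspidal of depth $r>0$.

The prime $p$ is now very good. Let $\mathsf G\supset\mathsf T$ be the split group in characteristic $p$ with the root datum of $G$. Let $\bar{\mathfrak g}$ be its Lie algebra and $\Phi$ its root system. We use the following facts [SpSt, Stb2, Ja].

- **(L1)** The centre of $\bar{\mathfrak g}$ is zero, and $X^*(\mathsf T)/\mathbb Z\Phi$ has order prime to $p$.
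- **(L2)** The normalised Killing form on the Chevalley lattice is perfect over $\mathbb Z_{(p)}$.
- **(L3)** Nilpotent orbits in $\bar{\mathfrak g}$ are stable under nonzero scalars. The tangent space to such an orbit at $Y$ is $[\bar{\mathfrak g},Y]$.
- **(L4)** For $Y\in\operatorname{Lie}\mathsf T$, the set $\{\alpha:d\alpha(Y)=0\}$ is a Levi subsystem of $\Phi$. Its Weyl group is the full stabiliser of $Y$ in the Weyl group of $\Phi$.

By (L2), $\mathfrak g$ has a $G_{\rm ad}$-invariant symmetric form $\kappa$ with $\mathfrak g_{y,s}^\perp=\mathfrak g_{y,(-s)+}$. For lattices, $\perp$ means pairing into $\mathfrak p$. Each $X\in\mathfrak g_{y,-r}$ defines the character $\chi_X=\psi(\kappa(X,\cdot))$ of
$$G_{y,r/2+}/G_{y,r+}\cong\mathfrak g_{y,r/2+}/\mathfrak g_{y,r+}.$$
Let $\operatorname{End}_{y,s}$ be the set of endomorphisms of $\mathfrak g$ that map $\mathfrak g_{y,t}$ into $\mathfrak g_{y,t+s}$ for all $t$.

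**Specialisation.** Let $E$ be a tame splitting field, and put $\mathrm{gr}_y=\bigoplus_s\mathfrak g(E)_{y,s}/\mathfrak g(E)_{y,s+}$. Choose a uniformiser of $E$, and a Chevalley basis for a split maximal torus whose apartment contains $y$. These choices identify $\mathrm{gr}_y$ with $\bar{\mathfrak g}\otimes k_E[t^{\pm1}]$. Setting $t=1$ gives a Lie algebra homomorphism
$$\mathrm{sp}:\mathrm{gr}_y\to\bar{\mathfrak g}.$$
It maps the piece of degree $s$ isomorphically onto a subspace $\bar{\mathfrak g}_s$, and these subspaces grade $\bar{\mathfrak g}$ by $\mathbb R/\mathrm{val}(E^\times)$.

The reductive quotient of $G(E)_{y,0}$ is the connected subgroup $\mathsf G_0\subset\mathsf G$ containing $\mathsf T$ with Lie algebra $\bar{\mathfrak g}_0$. It acts on each $\bar{\mathfrak g}_s$ by the adjoint action. By (L1), $\operatorname{ad}$ is injective on $\mathrm{gr}_y$. Hence, for $u\in\mathfrak g$ and $g\in G_{y,0+}$,
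$$u\in\mathfrak g_{y,s}\iff\operatorname{ad}u\in\operatorname{End}_{y,s},\qquad g\in G_{y,s}\iff\operatorname{Ad}g-1\in\operatorname{End}_{y,s}\quad(s>0).\tag{1}$$

For a tame twisted Levi subgroup $L$, let $\mathcal B_L\subset\mathcal B(G)$ be the image of the extended building of $L$. It is convex.

**Proposition 5.1.** *Let $q\geq\dim\mathfrak g$ be an even power of $p$ such that $R=qr$ lies in $\mathbb Z_{(p)}$. There exist a tame twisted Levi subgroup $L\subsetneq G$, an element $Z$ of the Lie algebra of its connected centre, a point $x\in\mathcal B_L$, and $X\in\mathfrak l_{x,-r}$ such that:*

1. *$\mathrm{val}\,d\alpha(Z)=-R$ for every absolute root $\alpha$ of $G$ that is not a root of $L$;*
2. *$(\operatorname{ad}X)^q-\operatorname{ad}Z\in\operatorname{End}_{x,(-R)+}$;*
3. *the character $\chi_X$ of $G_{x,r}$ occurs in $V$.*

*Proof.* Choose $x$ and $X\in\mathfrak g_{x,-r}$ satisfying (3). Choose a tame Galois splitting field $E$, with group $\Gamma$, such that $R\in\mathrm{val}(E^\times)$. We enlarge $E$ by unramified extensions when needed. Let $\bar X$ be the class of $X$ in degree $-r$ of $\mathrm{gr}_x$, and put $X_0=\mathrm{sp}(\bar X)$.

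*Step 1: $X_0$ is not nilpotent.* Suppose it is, and let $O$ be its $\mathsf G$-orbit over $\bar k_E$. We use the tangent space argument of Richardson and Vinberg. At any point $Y$ of $O\cap\bar{\mathfrak g}_{-r}$, the tangent space lies in
$$[\bar{\mathfrak g},Y]\cap\bar{\mathfrak g}_{-r}=[\bar{\mathfrak g}_0,Y].$$
So every $\mathsf G_0$-orbit in $O\cap\bar{\mathfrak g}_{-r}$ is open there. The connected set $\bar k_E^\times X_0$ therefore lies in one orbit, whose closure contains $0$.

By the Hilbert–Mumford criterion, a cocharacter of $\mathsf G_0$ contracts $X_0$ to $0$. Moving $x$ slightly in the corresponding direction, we find $\epsilon>0$ such that
$$\{y\in\mathcal B(G_E):X\in\mathfrak g(E)_{y,-r+\epsilon}\}$$
is nonempty. This set is closed, convex and $\Gamma$-stable, so it contains a point $y\in\mathcal B(G)$.

For $x'\in(x,y]$ near $x$, we have $X\in\mathfrak g_{x',(-r)+}$ and $G_{x',r}\subset G_{x,r}$. Then $\chi_X$ is trivial on $G_{x',r}$. Hence $V$ has depth less than $r$, a contradiction.

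*Step 2: a tame torus.* Let $Z_0=X_0^{[q]}$, the iterated $p$-operation, so that $\operatorname{ad}Z_0=(\operatorname{ad}X_0)^q$. This operator is semisimple because $q\ge\dim\mathfrak g$. It is nonzero by Step 1, and it is homogeneous of degree $-R\equiv0$. By (L1), $Z_0$ is a nonzero semisimple element of $\bar{\mathfrak g}_0$.

Let $\bar Z\in\mathrm{gr}_x$ be the element of degree $-R$ with $\mathrm{sp}(\bar Z)=Z_0$. Then $\operatorname{ad}\bar Z=(\operatorname{ad}\bar X)^q$, so $\bar Z$ is fixed by $\Gamma$.

The connected centraliser $\mathsf H$ of $\bar Z$ in $\mathsf G_0$ is reductive, of maximal rank, and $\Gamma$-stable. The Lie algebra of each of its maximal tori contains $Z_0$. The inertia subgroup $I\subset\Gamma$ is cyclic of order prime to $p$. Choose a maximal torus of $(\mathsf H^I)^\circ$ defined over the residue field of $F$. By [Stb1], its centraliser $\mathsf T'$ in $\mathsf H$ is a maximal torus. It is $\Gamma$-stable, and we may assume that it splits over $k_E$.

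Consider the split maximal tori $T$ of $G_E$ whose apartment contains $x$ and whose reduction is $\mathsf T'$. They form one orbit under $G(E)_{x,0+}$, with stabilisers $T(E)_{0+}$.

Suppose some $G(E)_{x,s}$-orbit of such tori is $\Gamma$-stable, where $s>0$. The $G(E)_{x,s+}$-orbits inside it form a torsor under the degree $s$ piece of $\mathrm{gr}_x$ modulo its $\mathsf T'$-fixed part. Since $H^1(\Gamma,-)$ vanishes on this space, one of these orbits is $\Gamma$-stable. Passing to the limit, we obtain such a torus $T$ defined over $F$.

*Step 3: lifting $\bar Z$.* We now have $\bar Z\in\mathfrak t(E)_{-R}/\mathfrak t(E)_{(-R)+}$. The set $\Phi_L=\{\alpha:d\alpha(\bar Z)=0\}$ is a proper $\Gamma$-stable Levi subsystem, by (L1) and (L4). It defines a tame twisted Levi subgroup $L\supset T$, and $x\in\mathcal B_L$.

Let $\mathfrak a$ be the Lie algebra of the connected centre of $L$. Since $X^*(T)/\mathbb Z\Phi_L$ has no $p$-torsion, $\bar Z$ lies in $\mathfrak a(E)_{-R}/\mathfrak a(E)_{(-R)+}$. By tame descent it lifts to some $Z\in\mathfrak a_{-R}$. Properties (1) and (2) hold.

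Finally, $[\bar Z,\bar X]=(\operatorname{ad}\bar X)^q\bar X=0$. So we may change $X$ within its coset modulo $\mathfrak g_{x,(-r)+}$ to make it lie in $\mathfrak l$. ∎

## 6. Intertwining

Fix $q,R,L,T,Z,x$ as above. Let $\mathfrak n$ be the orthogonal complement of $\mathfrak l$ for $\kappa$. For $y\in\mathcal B_L$ we have $\mathfrak g_{y,s}=\mathfrak l_{y,s}\oplus\mathfrak n_{y,s}$, and $\operatorname{ad}Z$ maps $\mathfrak n_{y,s}$ onto $\mathfrak n_{y,s-R}$.

Let $\bar L$ be the group of rational points of the algebraic image of $L$ in $G_{\rm ad}$. Put
$$\Omega=\{X\in\mathfrak l:\text{every eigenvalue of }(\operatorname{ad}X)^q-\operatorname{ad}Z\text{ on }\mathfrak g\text{ has valuation}>-R\}.$$
This set is $\bar L$-stable. For $y\in\mathcal B_L$, put $\Omega_y=\Omega\cap\mathfrak l_{y,-r}$.

**Lemma 6.1.** *An element $X\in\mathfrak l_{y,-r}$ lies in $\Omega$ if and only if $(\operatorname{ad}X)^q-\operatorname{ad}Z\in\operatorname{End}_{y,(-R)+}$. Consequently $\Omega_y$ is a union of cosets of $\mathfrak l_{y,(-r)+}$. For $X\in\Omega_y$, the map $\operatorname{ad}X$ sends $\mathfrak n_{y,s}$ onto $\mathfrak n_{y,s-r}$ for every $s$.*

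*Proof.* The eigenvalue condition says that $(\operatorname{ad}\bar X)^q-\operatorname{ad}\bar Z$ is nilpotent on $\mathrm{gr}_y$. After specialisation, this is a difference of two commuting semisimple operators. So it is nilpotent only if it is zero. The other assertions follow. ∎

**Lemma 6.2.** *If $X_1,X_2\in\Omega$ and $a\in G_{\rm ad}$ satisfy $a(X_1)=X_2$, then $a\in\bar L$.*

*Proof.* Work over an algebraic closure. After multiplying $a$ on both sides by elements of $L$, we may assume that the semisimple parts $S_i$ of the $X_i$ lie in $\mathfrak t$. The definition of $\Omega$ gives
$$\mathrm{val}\big(d\alpha(S_i)^q-d\alpha(Z)\big)>-R\qquad(\alpha\in\Phi).$$
In particular $d\alpha(S_1)\ne0$ for $\alpha\notin\Phi_L$. So the connected centraliser of $S_1$ lies in $L$.

This centraliser contains both $T$ and $a^{-1}(T)$. Modifying $a$ by one of its elements, we may assume that $a$ normalises $T$. The resulting Weyl group element takes $S_1$ to $S_2$, so it fixes $\bar Z$ by the displayed inequality. By (L4), it lies in the Weyl group of $L$. ∎

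**Lemma 6.3.** *For $y\in\mathcal B(G)$ there is a unique bijection $\exp_y:\mathfrak g_{y,r/2}/\mathfrak g_{y,r+}\to G_{y,r/2}/G_{y,r+}$ such that*
$$\operatorname{Ad}(\exp_yu)\equiv1+\operatorname{ad}u+\tfrac12(\operatorname{ad}u)^2\pmod{\operatorname{End}_{y,r+}}.$$
*It extends the Moy–Prasad isomorphism and is $G_{\rm ad}$-equivariant. Moreover:*

- *(a) $\exp_y(u)\exp_y(v)=\exp_y(u+v+\frac12[u,v])$.*
- *(b) If $z$ is near $y$ and $u\in\mathfrak g_{z,r/2}$, then every representative of $\exp_yu$ represents $\exp_zu$.*
- *(c) For any $y,z$ and any $u\in\mathfrak g_{y,r/2+}\cap\mathfrak g_{z,r/2+}$, some element of $G$ represents both $\exp_yu$ and $\exp_zu$.*

*Proof.* First work over $E$. The group $G(E)_{y,r/2}$ is generated by root elements $x_\alpha(c)$ and torus elements $\nu(1+c)$, with $\nu$ a cocharacter. These satisfy the congruence, with $u=ce_\alpha$ and $u=(c-c^2/2)\,d\nu(1)$ respectively.

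Modulo $\operatorname{End}_{y,r+}$, the operators on the right multiply according to the rule in (a). So every $g\in G(E)_{y,r/2}$ satisfies the congruence for some $u$. By (1), the classes of $g$ and $u$ determine each other. On each graded piece, $g\mapsto u$ is the Moy–Prasad isomorphism, so the map is bijective. Uniqueness gives equivariance, and tame descent gives the statement over $F$.

In (b), representatives of $\exp_yu$ and $\exp_zu$ both lie in $G_{z,0+}$. Their adjoint actions agree modulo $\operatorname{End}_{z,r+}$, so (1) applies.

For (c), decompose $u$ over $E$ with respect to a split maximal torus whose apartment contains $y$ and $z$. The product of the corresponding root and torus elements represents both exponentials. The set of all common representatives is a $\Gamma$-stable coset of $G(E)_{y,r+}\cap G(E)_{z,r+}$. By tame descent it has a rational point. ∎

For $y\in\mathcal B_L$, let $J_y\supset J_y^+\supset N_y$ be the subgroups containing $G_{y,r+}$ that correspond under $\exp_y$ to
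$$\mathfrak l_{y,r}\oplus\mathfrak n_{y,r/2},\qquad\mathfrak l_{y,r}\oplus\mathfrak n_{y,r/2+},\qquad\mathfrak l_{y,r+}\oplus\mathfrak n_{y,r/2+}.$$
The generators above show that these are Yu's groups $(L,G)_{y,(\cdot,\cdot)}$ with the same indices. The quotient $J_y^+/N_y\cong\mathfrak l_{y,r}/\mathfrak l_{y,r+}$ is central in $J_y/N_y$.

For $X\in\mathfrak l_{y,-r}$, let $V_{y,X}$ be the $\chi_X$-eigenspace of $J_y^+$ in $V$. It is $J_y$-stable. The space $V^{N_y}$ is the orthogonal sum of the $V_{y,X}$, for $X$ modulo $\mathfrak l_{y,(-r)+}$. Put
$$V_y=\bigoplus_{X\in\Omega_y/\mathfrak l_{y,(-r)+}}V_{y,X}\ \subset\ V^{G_{y,r+}}.$$

Let $G^\sharp$ be the group of pairs $(a,A)$ as in (P2), with $A$ unitary. Every $A$ in (P2) is a scalar multiple of a unitary one. Let $L^\sharp\subset G^\sharp$ be the subgroup where $a\in\bar L$. It contains the image of $L$ under $l\mapsto(\bar l,\pi(l))$. For $(a,A)\in L^\sharp$ we have $AV_{y,X}=V_{ay,a(X)}$.

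**Proposition 6.4.** *We have $V_x\ne0$. If $(a,A)\in G^\sharp$ and $\langle AV_y,V_y\rangle\neq0$, then $a\in J_y\bar LJ_y$.*

*Proof.* We first prove a claim. Let $s>-r$ and $Y\in\Omega_y+\mathfrak n_{y,s}$. Then $Y$ is conjugate under $G_{y,r+s}$ to an element of $\Omega_y$. If $s\ge-r/2$, the conjugating element can be taken in $J_y$.

Write $Y=Y_{\mathfrak l}+Y_{\mathfrak n}$. By Lemma 6.1 there is $u\in\mathfrak n_{y,r+s}$ with $[u,Y_{\mathfrak l}]=-Y_{\mathfrak n}$. Choose $j\in G_{y,r+s}$ with leading term $u$, taking $j\in J_y$ if $s\ge-r/2$. Then
$$\operatorname{Ad}(j)Y\in Y_{\mathfrak l}+\mathfrak g_{y,s+}\subset\Omega_y+\mathfrak n_{y,s+}.$$
Iterating and passing to the limit proves the claim.

By Proposition 5.1, some character $\chi_Y$ of $G_{x,r/2+}$ with $Y\in\Omega_x+\mathfrak n_{x,(-r)+}$ occurs in $V$. By the claim we may take $Y\in\Omega_x$. Hence $V_x\ne0$.

Now suppose $\langle AV_{y,X'},V_{y,X}\rangle\neq0$ with $X,X'\in\Omega_y$. Then $\chi_X$ and $\chi_{a(X')}$ agree on $J_y^+\cap a(J_y^+)$. Put $\mathfrak j=\mathfrak l_{y,r}\oplus\mathfrak n_{y,r/2+}$. Lemma 6.3(c) gives
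$$X-a(X')\in(\mathfrak j\cap a\mathfrak j)^\perp=\mathfrak j^\perp+a\mathfrak j^\perp,\qquad\text{where }\ \mathfrak j^\perp=\mathfrak l_{y,(-r)+}\oplus\mathfrak n_{y,-r/2}.$$
So $a$ carries some element of $\Omega_y+\mathfrak n_{y,-r/2}$ to another. The claim and Lemma 6.2 finish the proof. ∎

## 7. Descent to L

Let $L'$ be the derived group of $L$. It is simply connected. For $y\in\mathcal B_L$, put $K_y=L'_{y,r+}$.

### 7.1. The Weil representation attached to Z

Give $\mathfrak n$ the $\bar L$-invariant symplectic form $\omega(b,b')=\kappa([Z,b],b')$. Let $(\varrho,S)$ be the smooth irreducible unitary Heisenberg representation, so that
$$\varrho(b)\varrho(b')=\psi\big(\tfrac12\omega(b,b')\big)\,\varrho(b+b').\tag{2}$$
The lattices $\Lambda_y=\mathfrak n_{y,R/2}$ and $\Lambda_y^+=\mathfrak n_{y,R/2+}$ are dual to each other for $\omega$. Put $S_y=S^{\Lambda_y^+}$. This is the unique irreducible representation of $\Lambda_y$ that satisfies (2) and is trivial on $\Lambda_y^+$.

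Let $\mathrm{Mp}$ be the group of pairs $(g,M)$ with $g\in\mathrm{Sp}(\mathfrak n)$, $M$ unitary on $S$, and $M\varrho(b)M^{-1}=\varrho(gb)$. We use the following from [MVW, Chapters 2 and 3]. The group $\mathrm{Mp}$ is a central extension of $\mathrm{Sp}(\mathfrak n)$ by the circle, compatible with orthogonal sums. It has a character $\delta$ whose restriction to the circle is squaring. It splits over the unitary groups (for quadratic extensions) and general linear groups that occur in dual pairs.

The operator $\operatorname{ad}Z|_{\mathfrak n}$ is invertible, semisimple and skew for $\omega$. Its centraliser in $\mathrm{Sp}(\mathfrak n)$ is therefore a product of such unitary and general linear groups. We obtain a unitary representation $\mu$ of $\bar L$ on $S$ with $\mu(a)\varrho(b)\mu(a)^{-1}=\varrho(a(b))$.

**Lemma 7.1.** *The group $L'_{y,0+}$ acts trivially on $S_y$.*

*Proof.* It acts trivially on $\Lambda_y/\Lambda_y^+$, hence by scalars on $S_y$. Choose a self-dual lattice $\Lambda$ between $\Lambda_y^+$ and $\Lambda_y$. It is stable under $L'_{y,0+}$.

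Each element of the stabiliser of $\Lambda$ in $\mathrm{Sp}(\mathfrak n)$ has a unique lift to $\mathrm{Mp}$ that fixes the line $S^\Lambda\subset S_y$ pointwise. This defines a splitting $\mu_\Lambda$. The stabiliser is $\mathrm{Sp}_{2k}(\mathfrak o)$ with $2k=\dim\mathfrak n\geq4$. This group is perfect, so $\delta\circ\mu_\Lambda=1$.

Every abstract character of $L'$ is trivial on $L'_{y,0+}$. Indeed, the isotropic simple factors are perfect [PR]. The anisotropic ones are groups $\mathrm{SL}_1(D)$, whose commutator subgroup is the Sylow pro-$p$ subgroup [Ri]. So $\delta\circ\mu=1$ on $L'_{y,0+}$.

On $L'_{y,0+}$, the splittings $\mu$ and $\mu_\Lambda$ therefore differ by a character whose square is trivial. As $p$ is odd, that character is trivial. Thus $\mu(L'_{y,0+})$ fixes $S^\Lambda$ pointwise, and the scalars equal $1$. ∎

### 7.2. Factoring out the Heisenberg representation

Put $m=(q-1)/2$, which is even. For $X\in\Omega_y$, Lemma 6.1 shows that $(\operatorname{ad}X)^m$ maps $\Lambda_y$ onto $\mathfrak n_{y,r/2}$ and $\Lambda_y^+$ onto $\mathfrak n_{y,r/2+}$. For $b,b'\in\Lambda_y$, invariance of $\kappa$ gives the key identity
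$$\kappa\big(X,[(\operatorname{ad}X)^mb,(\operatorname{ad}X)^mb']\big)=\kappa\big((\operatorname{ad}X)^qb,b'\big)\equiv\omega(b,b')\pmod{\mathfrak p}.\tag{3}$$

For $b\in\Lambda_y$, define an operator $\varrho_y(b)$ on $V_y$ by
$$\varrho_y(b)|_{V_{y,X}}=\pi\big(\exp_y((\operatorname{ad}X)^mb)\big).$$
This depends only on the class of $X$, because $N_y$ acts trivially. By (3) and Lemma 6.3(a), $\varrho_y$ satisfies (2). It is trivial on $\Lambda_y^+$. Hence
$$V_y=S_y\otimes W_y,\qquad W_y=\operatorname{Hom}_{\Lambda_y}(S_y,V_y).$$
Give $W_y$ the inner product that makes this identification isometric.

An element $(a,A)\in L^\sharp$ satisfies $A\varrho_y(b)A^{-1}=\varrho_{ay}(a(b))$. It therefore maps $W_y$ isometrically onto $W_{ay}$, by $\varphi\mapsto A\varphi\mu(a)^{-1}$. By Lemma 7.1, $K_y$ acts trivially on $W_y$.

**Lemma 7.2.** *Let $z\in\mathcal B_L$ be near $y$. Then $V_z=V_y^{N_z}$ and $S_z=S_y^{\Lambda_z^+}$. Restriction to $S_z$ identifies $W_y^{K_z}$ isometrically with $W_z$. The inclusion $V_z\subset V_y$ is the tensor product of the inclusions $S_z\subset S_y$ and $W_z\subset W_y$.*

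*Proof.* By (B1) and Lemma 6.3(b), we have $N_y\subset N_z\subset J_z\subset J_y$ and $\Lambda_y^+\subset\Lambda_z^+\subset\Lambda_z\subset\Lambda_y$. The statement about $S_z$ follows.

The space $V^{N_z}$ is the sum of the spaces $V_{y,X}^{N_z}$, for $X\in\mathfrak l_{y,-r}$. If such a space is nonzero, then $\chi_X$ is trivial on $L_{z,r+}$. This means that $X\in\mathfrak l_{z,-r}$. The group $J_z^+=L_{z,r}N_z$ then acts on the space by $\chi_X$, so $V_{y,X}^{N_z}\subset V_{z,X}$. Since the condition $X\in\Omega$ does not depend on a point of the building, we get $V_z=V_y^{N_z}$.

Let $V_y'$ be the sum of the $V_{y,X}$ with $X\in\Omega_z$. Using $L_{z,r+}=K_zL_{y,r+}$ and Lemma 7.1, we have
$$V_y'=V_y^{L_{z,r+}}=V_y^{K_z}=S_y\otimes W_y^{K_z}.$$
The group $N_z$ is generated by $N_y$, $L_{z,r+}$ and $\exp_y(\mathfrak n_{z,r/2+})$. For $X\in\Omega_z$ we have $(\operatorname{ad}X)^m\Lambda_z^+=\mathfrak n_{z,r/2+}$. Therefore
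$$V_z=(V_y')^{\varrho_y(\Lambda_z^+)}=S_z\otimes W_y^{K_z}.$$
Finally, $\varrho_y(b)=\varrho_z(b)$ on $V_z$ for $b\in\Lambda_z$, by Lemma 6.3(b) and the inclusions $V_{y,X}^{N_z}\subset V_{z,X}$. This identifies $W_y^{K_z}$ with $W_z$. ∎

Let $e_y:V\to V_y$ and $f_y:S\to S_y$ be the orthogonal projections.

**Proposition 7.3.** *For all $y,z\in\mathcal B_L$ there is a unique map $T_{zy}:W_y\to W_z$ with*
$$e_z|_{V_y}=f_z|_{S_y}\otimes T_{zy}.\tag{4}$$
*These maps are $L^\sharp$-equivariant, and satisfy $T_{yy}=1$ and $T_{zy}^*=T_{yz}$. If $z'$ is near $z$, then $T_{z'z}$ is the orthogonal projection onto $W_{z'}\subset W_z$, and $T_{z'y}=T_{z'z}T_{zy}$.*

*Proof.* For uniqueness, it suffices to show that $f_zf_y\neq0$. Up to a positive scalar, $f_zf_y$ is obtained by integrating $\varrho$ against the twisted convolution of the characteristic functions of $\Lambda_z^+$ and $\Lambda_y^+$. That convolution is nonzero at $0$, and $\varrho$ is faithful on $C_c^\infty(\mathfrak n)$.

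For existence, call $w\in[y,z]$ *good* if $T_{wy}$ exists. The point $y$ is good. If $w$ is good, then so is every $w'$ near $w$, because $e_{w'}=e_{w'}e_w$, $f_{w'}=f_{w'}f_w$, and Lemma 7.2 applies.

Conversely, let $w'\in[y,w]$ be near $w$. By (B2),
$$N_{w'}=(N_{w'}\cap N_y)(N_{w'}\cap N_w).$$
The group $N_{w'}$ lies in $J_w$, so it commutes with $e_w$. It follows that $e_wV_y\subset V_w^{N_{w'}}=V_{w'}$. Thus $e_w=e_{w'}$ on $V_y$. The same argument with the lattices $\Lambda^+$ gives $f_w=f_{w'}$ on $S_y$. By Lemma 7.2, if $w'$ is good then $w$ is good.

These two facts show that the largest initial interval of good points in $[y,z]$ is open and closed. Hence $z$ is good. The remaining assertions follow from uniqueness and Lemma 7.2. ∎

### 7.3. The descended representation

For $\varphi\in W_y$, put $i_y(\varphi)=(T_{zy}\varphi)_z\in\prod_{z\in\mathcal B_L}W_z$. Let
$$W=\sum_yi_y(W_y).$$
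The group $L^\sharp$ acts on $W$, and $i_y(W_y)\subset W^{K_y}$. In particular $W$ is a smooth representation of $L'$.

Every $s\in W$ satisfies $s_{z'}=T_{z'z}s_z$ for $z'$ near $z$. By (B3) and (4), every $s\in W$ has bounded support.

The rule $\langle s,i_z\varphi\rangle=\langle s_z,\varphi\rangle$ defines an $L^\sharp$-invariant hermitian form on $W$. It is well defined because $T_{zy}^*=T_{yz}$. By (4), for $\xi\otimes\varphi\in V_y$ and $\xi'\otimes\varphi'\in V_z$,
$$\langle\xi\otimes\varphi,\ \xi'\otimes\varphi'\rangle_V=\langle\xi,\xi'\rangle_S\,\langle i_y\varphi,i_z\varphi'\rangle_W.\tag{5}$$

**Lemma 7.4.** *If $s\in W^{K_y}$, then $s=i_y(s_y)$. Hence $W^{K_y}=i_y(W_y)$, and averaging over $K_y$ is the map $s\mapsto i_y(s_y)$.*

*Proof.* Subtracting $i_y(s_y)$, we may assume $s_y=0$. We show that $s$ vanishes along any segment $[y,z]$. If $s_w=0$, then $s$ vanishes near $w$.

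Conversely, suppose $s_{w'}=0$ for some $w'\in[y,w]$ near $w$. The group $K_{w'}=(K_{w'}\cap K_y)(K_{w'}\cap K_w)$ fixes $w$. Its first factor fixes $s$, and its second factor acts trivially on $W_w$. So $s_w\in W_w^{K_{w'}}=W_{w'}$. Hence $s_w$ equals its projection $s_{w'}=0$.

As in Proposition 7.3, it follows that $s_z=0$. The last assertion holds because averaging over $K_y$ does not change $s_y$. ∎

**Lemma 7.5.** *The connected centre of $L$ is anisotropic, so $\mathcal B_L=\mathcal B(L')$. Moreover $W$ contains an irreducible supercuspidal representation of $L'$ of depth at most $r$.*

*Proof.* By Proposition 6.4 there is a nonzero $s\in W^{K_x}$. If $z$ has the same image as $x$ in $\mathcal B(L')$, then $K_z=K_x$. Lemma 7.4 then gives $s_z\neq0$. Since $s$ has bounded support, this fibre of $\mathcal B_L\to\mathcal B(L')$ is bounded. This proves the first assertion.

By Lemma 7.4, the $K_x$-average of $ls$ vanishes unless $l^{-1}x$ lies in the support of $s$. This confines $l\in L'$ to a compact set.

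Let $\sigma$ be an irreducible quotient of the $L'$-representation generated by $s$. It has a nonzero $K_x$-fixed vector, and hence a nonzero compactly supported matrix coefficient. So $\sigma$ is supercuspidal of depth at most $r$. By projectivity it embeds in $W$. ∎

## 8. Proof of Theorem B

We argue by induction on $\dim G$, over all base fields of residue characteristic $p$. By §§3–4, we may assume that $G$ is not of type $A$ and that $V$ has depth $r>0$.

The group $L'$ is a product of restrictions of scalars, along tame extensions, of tame absolutely almost simple simply connected groups. These groups have smaller dimension than $G$, and $p$ is good for them. So $L'$ has (P).

By Lemma 7.5, we may apply Lemma 3.1 to $L'\to L^\sharp\to L'_{\rm ad}$ and $W$. We obtain mutually orthogonal subspaces $W^0[y]\subset W^{K_y}$, not all zero, which $L^\sharp$ permutes compatibly with its action on $\mathcal B_L$. By Lemma 7.4, $W^0[y]=i_y(M_y)$ for a unique subspace $M_y\subset W_y$. Put
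$$U_y=S_y\otimes M_y\subset V_y.$$
Then $AU_y=U_{ay}$ for $(a,A)\in L^\sharp$. By (5), $U_y\perp U_z$ for $y\ne z$.

Each $U_y$ is $J_y$-stable. Indeed, it is stable under $L_{y,r}$, so it is the sum of its intersections with the spaces $V_{y,X}$. On each intersection, $J_y^+$ acts by scalars. Each intersection is also stable under $\varrho_y(\Lambda_y)$, which supplies all the operators $\pi(\exp_yu)$ with $u\in\mathfrak n_{y,r/2}$.

Fix $y$ with $U_y\neq0$. Suppose that $(a,A)\in G^\sharp$ and $\langle AU_y,U_y\rangle\ne0$. By Proposition 6.4, we can write $A=\pi(j_1)A'\pi(j_2)$ and $a=\bar j_1l\bar j_2$, with $j_1,j_2\in J_y$ and $(l,A')\in L^\sharp$. Since $U_y$ is $J_y$-stable, we get $\langle U_{ly},U_y\rangle\neq0$. Therefore $ly=y$, and so $ay=y$. We have proved that
$$ay\ne y\ \Longrightarrow\ AU_y\perp U_y\qquad\text{for all }(a,A)\in G^\sharp.\tag{6}$$

Let $V[y]$ be the span of the translates of $U_y$ under the stabiliser of $y$ in $G^\sharp$. It lies in $V^{G_{y,r+}}$. Put $V[ay]=AV[y]$ for $(a,A)\in G^\sharp$, and $V[z]=0$ for $z$ outside the orbit of $y$.

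By (6), these subspaces are mutually orthogonal. Their sum is nonzero and $G$-stable, so it equals $V$. Properties (P1) and (P2) hold by construction. This proves Theorem B, and with it Theorem A. ∎
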